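# Pinsker's theorem under federated differential privacy: exact minimax risk and adaptation at no cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of nonparametric regression under federated Gaussian or concentrated differential privacy, including its leading constant as the privacy budgets tend to zero. The number of servers, their sample sizes and the amount of interaction are arbitrary, so the central and local models are included. A single two-round protocol attains this risk without knowing the smoothness. The lower bound comes from a theorem that holds in every statistical model: each interactive private estimator is matched locally, up to a factor tending to one, by a one-round Gaussian mechanism. Under pure differential privacy, two rounds attain the minimax rate over Besov balls adaptively and with no logarithmic loss. The logarithmic cost of global adaptation is therefore not intrinsic to privacy.

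## 1. Introduction

### 1.1 Setting

We use the model of Cai, Chakraborty and Vuursteen [1]. Server $j\in\{1,\dots,m\}$ has a privacy budget $\mu_j\in(0,1]$ and holds $n_j$ independent records $Z_{ji}=(X_{ji},Y_{ji})$, where
$$Y=f(X)+\xi,\qquad X\sim U[0,1],\quad \xi\sim N(0,1)\ \text{ independent}.$$

A *protocol* produces a public transcript $T$, consisting of a random seed and finitely many messages. Each message is written by a server determined by the transcript so far. It is a function of that transcript, the server's records and the server's private randomness. Records may be reused. A protocol has *one round* if its messages depend on the transcript only through the seed. Estimators are functions of $T$. All spaces are standard Borel.

Let $P,P'$ be the laws of $T$ for any two data sets that differ in one record of server $j$. The protocol is

- **CDP** if the Rényi divergences satisfy $D_a(P\|P')\le a\mu_j^2/2$ for all $a>1$ (zero-concentrated privacy [12]);
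- **GDP** if testing $P$ against $P'$ is at least as hard as testing $N(0,1)$ against $N(\mu_j,1)$ (Gaussian privacy [13]);
- **pure DP** if $P\le e^{\mu_j}P'$, that is, $\varepsilon_j=\mu_j$ and $\delta_j=0$.

GDP and pure DP each imply CDP [12, 13]. The central model is $m=1$, and the local model is $n_j\equiv1$.

Put $N=\sum_jn_j$, $M=\sum_jn_j^2\mu_j^2$, $\mu_*=\max_j\mu_j$, and
$$h_j(K)=n_j^2\mu_j^2\wedge n_jK,\qquad H(K)=\sum_jh_j(K),\qquad \Lambda=H(1).$$
As in [1], for smoothness $\alpha$ let $D$ solve $D^{2\alpha+2}=H(D)$.

All limits are taken as $\Lambda\to\infty$. Constants and $o(1)$ terms are uniform in $m$, $(n_j)$ and $(\mu_j)$. They are also uniform for smoothness and radius $(\alpha,R)$ in any compact subset of $(1/2,\infty)\times(0,\infty)$.

### 1.2 Previous results

For one-round $(\varepsilon,\delta)$-private protocols and Besov balls, [1] places the minimax squared $L_2$ risk between $cD^{-2\alpha}$ and $CD^{-2\alpha}\log N\log(1/\delta)$. It leaves adaptation open. Cai and Li [2] extend the lower bound, up to constants, to fully interactive CDP protocols.

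The adaptive private estimators of [4, 5] lose logarithmic factors. The sharpest adaptive result is in [3], for density estimation with $n_j=n$ and $\varepsilon_j=\varepsilon$. It gives the rate
$$N^{-2\alpha/(2\alpha+1)}+\big(\log N/(mn^2\varepsilon^2)\big)^{\alpha/(\alpha+1)},$$
and states that the logarithm is unavoidable, even in the central model.

Without privacy, Pinsker [6] found the exact minimax constant, and Efromovich and Pinsker [7] attained it adaptively. With privacy, exact constants are known for locally private parametric models [8, 9]. Gaussian noise is known to be optimal among a class of additive noises [11], and optimal up to constants for unbiased mean estimation [10]. To my knowledge, no analogue of Pinsker's theorem was known in the central, local or federated model.

### 1.3 New results

The first theorem assumes no statistical model.

**Theorem 1 (Gaussian domination).** There is an absolute constant $C_0$ with the following property. Let all records be independent, those of server $j$ having an arbitrary law $P_j$. Let $G\in\mathbb R^d$ be a square-integrable function of the transcript of a CDP protocol. Then there are $P_j$-centred functions $\varphi_j$ with values in $\mathbb R^d$, and matrices $\Sigma_j\succeq0$, such that:

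(a) $|c^\top(\varphi_j(z)-\varphi_j(z'))|\le\mu_j(c^\top\Sigma_jc)^{1/2}$ for all $c,z,z'$;

(b) $E[G\sum_is(Z_{ji})]=n_j\int\varphi_j\,s\,dP_j$ for every centred $s\in L_2(P_j)$;

(c) $\sum_j(n_j\operatorname{Cov}\varphi_j+\Sigma_j)\preceq(1+C_0\mu_*)\operatorname{Cov}G$.

To interpret this, let server $j$ release $\sum_i\varphi_j(Z_{ji})+N(0,\Sigma_j)$. By (a), this one-round protocol is GDP. By (b), the mean of the sum of the releases has the same derivative as the mean of $G$ along every smooth submodel. By (c), its covariance is essentially no larger.

The second theorem concerns Sobolev balls. Let $e_0=1$, and for $k\ge1$ let $e_k=\sqrt2\cos2\pi kx$ and $e_{-k}=\sqrt2\sin2\pi kx$. Put $\theta_k=\langle f,e_k\rangle$, $\omega_k=1\vee2\pi|k|$, and
$$\Theta(\alpha,R)=\Big\{f:\sum_k\omega_k^{2\alpha}\theta_k^2\le R^2\Big\}.$$

A *design* for a finitely supported sequence $\gamma=(\gamma_k)$ consists of odd measurable functions $\psi_{jk}$ and numbers $s_{jk}\ge0$, finitely many of them nonzero, such that
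$$\sum_jE[\xi\psi_{jk}(\xi)]=\gamma_k\ \ \text{for all }k,\qquad \sup_y\sum_k\frac{\psi_{jk}(y)^2}{s_{jk}}\le1\ \ \text{for all }j.\tag{1}$$
Here $0/0=0$. Let $V(\gamma)$ be the infimum over designs of the *cost*
$$\sum_{j,k}\Big(\frac{E\psi_{jk}(\xi)^2}{n_j}+\frac{4s_{jk}}{n_j^2\mu_j^2}\Big).$$
This is a convex program. With Pinsker's filters $\gamma^{\alpha,W}_k=(1-(\omega_k/W)^\alpha)_+$, define
$$r=\inf_{W>0}\big\{R^2W^{-2\alpha}+V(\gamma^{\alpha,W})\big\}.$$

**Theorem 2 (private Pinsker theorem).** Every estimator based on a CDP protocol satisfies
$$\sup_{f\in\Theta(\alpha,R)}E\|\hat f-f\|_2^2\ge\frac{1-o(1)}{1+C_0\mu_*}\,r.$$
There is a two-round GDP protocol, not depending on $(\alpha,R)$, whose estimator satisfies
$$\sup_{f\in\Theta(\alpha,R)}E\|\hat f-f\|_2^2\le(1+o(1))\,r.$$

Thus, when $\mu_*\to0$, the minimax risk $\mathcal R$ under either CDP or GDP is asymptotic to $r$, and it is attained adaptively.

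**Corollary 3.**

(i) If $\mu_*\to0$ and $\max_jn_j\mu_j^2=o(M^{1/(2\alpha+2)})$, then
$$\boxed{\ \mathcal R\sim(\alpha+1)\,R^{\frac2{\alpha+1}}\left(\frac{2\alpha}{\pi(\alpha+1)^2\sum_jn_j^2\mu_j^2}\right)^{\frac\alpha{\alpha+1}}.\ }$$
The second condition always holds in the local model.

(ii) If $\min_jn_j\mu_j^2/N^{1/(2\alpha+1)}\to\infty$, then both $\mathcal R$ and $r$ are asymptotic to Pinsker's non-private value
$$\big((2\alpha+1)R^2\big)^{\frac1{2\alpha+1}}\Big(\frac{\alpha}{\pi(\alpha+1)N}\Big)^{\frac{2\alpha}{2\alpha+1}}.$$

(iii) In the central model, $\mathcal R\sim r$ without assuming $\mu_*\to0$.

For pure DP we use the boundary-corrected wavelet basis [16], as in [1]. We again call it $(e_k)$ and group it into levels $I_0,I_1,\dots$ with $|I_l|\asymp2^l$. Let
$$\mathcal F(\alpha,R)=\Big\{f:\sum_{k\in I_l}\theta_k^2\le R^22^{-2\alpha l}\text{ for all }l\Big\}.$$
For $\alpha$ below the regularity of the basis, this is a ball of $B^\alpha_{2,\infty}$. Up to a constant factor in $R$, it contains the balls of $B^\alpha_{p,q}$, $p\ge2$, studied in [1, 3].

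**Theorem 4 (free adaptation under pure DP).** There is a two-round pure DP protocol, not depending on $(\alpha,R)$, such that for all large $\Lambda$
$$\sup_{f\in\mathcal F(\alpha,R)}E\|\hat f-f\|_2^2\le CD^{-2\alpha}.$$
The same holds for density estimation, where the records are drawn from a density $f\in\mathcal F(\alpha,R)$. If $m=1$, one round suffices. If $n_j\equiv1$, each server speaks only once.

For regression, this matches the lower bounds of [1, 2] for known smoothness.

Theorem 4 also shows that the global lower bound in [3, Theorem 2.1 and Corollary 2.1] cannot hold as stated. Take $m=1$ and $\varepsilon=N^{-1/2}$. Theorem 4 gives risk $O(N^{-\alpha/(\alpha+1)})$ uniformly over an interval of $\alpha$, whereas [3] asserts that a power of $\log N$ must be lost. The logarithm found in [3] is real for one-round local protocols (Proposition 10 below), so in general the second round is necessary.

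## 2. Proof of Theorem 1

The proof combines the rectangle property of communication protocols, Hájek's projection, and a directional Hammersley–Chapman–Robbins bound. The last device was used for unbiased private mean estimation in [10].

**Step 1: a three-point inequality.** Suppose the densities $p,p',p''$ pairwise satisfy the CDP inequalities with parameter $\mu\le1$. We claim that, for an absolute constant $C$,
$$\int\frac{(p-p')^2}{p''}\le\kappa^2:=\mu^2(1+C\mu).\tag{2}$$

Write $E'$ for expectation under $p'$, and let $\ell$ be either $\log(p/p')$ or $\log(p''/p')$. The CDP inequalities in the two directions give $E'e^{a\ell}\le e^{a(a-1)\mu^2/2}$ for $a>1$ and for $a<0$. Taking $a=\pm3/\mu$ yields $E'e^{3|\ell|/\mu}\le2e^6$.

By convexity, $|e^{\pm\ell}-1|\le\mu e^{|\ell|/\mu}$. So $p/p'-1$ and $p'/p''-1$ have $L_3(p')$ norm $O(\mu)$. By Hölder's inequality, the left side of (2) equals
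$$E'(p/p'-1)^2+E'\big[(p/p'-1)^2(p'/p''-1)\big]\le e^{\mu^2}-1+O(\mu^3).$$
This proves (2).

**Step 2: separating the servers.** Let $A_j$ consist of the records and private randomness of server $j$. The $A_j$ are independent given the seed. If they are independent given the current transcript, they remain so after the next message, because that message is a function of the current transcript and a single $A_j$. Hence they are independent given $T$.

Let $\mathcal H_j$ be the $L_2$ closure of the variables $E[w\mid T]$, where $w$ ranges over centred square-integrable functions of the records of server $j$. If $w,w'$ belong to different servers, conditional independence gives
$$E\big[E[w\mid T]\,E[w'\mid T]\big]=E[ww']=0.$$
So the spaces $\mathcal H_j$ are orthogonal to each other and to the constants.

Let $G_j$ be the coordinatewise projection of $G$ onto $\mathcal H_j$. It is a centred function of $T$, and
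$$\sum_j\operatorname{Cov}G_j\preceq\operatorname{Cov}G,\qquad E[Gw]=E[G_jw]\ \text{ for every }w\text{ of server }j.\tag{3}$$

**Step 3: one server.** Fix $j$, and write $n,\mu,Z_i$ for $n_j,\mu_j,Z_{ji}$. Let $Z_{-i}$ denote all other records on all servers. Let $p_z$ be the density of $T$ given $Z_{-i}$ and $Z_i=z$, and let $\bar p=\int p_z\,dP_j(z)$. Define
$$\varphi^{(i)}(z)=E\int G_j\,p_z,\qquad \Sigma^{(i)}=E\operatorname{Cov}(G_j\mid Z_{-i}).$$
The first quantity is finite for every $z$, since $\int p_z^2/\bar p\le e^{\mu^2}$. It is a version of $E[G_j\mid Z_i=z]$.

By (2) and convexity of $x\mapsto1/x$, we have $\int(p_z-p_{z'})^2/\bar p\le\kappa^2$. The Cauchy–Schwarz inequality then gives
$$|c^\top(\varphi^{(i)}(z)-\varphi^{(i)}(z'))|=\Big|E\int c^\top\big(G_j-E[G_j\mid Z_{-i}]\big)(p_z-p_{z'})\Big|\le\kappa(c^\top\Sigma^{(i)}c)^{1/2}.$$
Centred functions of distinct records are orthogonal. So the law of total covariance and Bessel's inequality give
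$$\operatorname{Cov}G_j\succeq\Sigma^{(i)}+\sum_{i'\ne i}\operatorname{Cov}\varphi^{(i')}.$$

Let $\varphi_j$ and $\bar\Sigma$ be the averages of $\varphi^{(i)}$ and $\Sigma^{(i)}$ over $i$. Jensen's inequality yields
$$|c^\top(\varphi_j(z)-\varphi_j(z'))|\le\kappa(c^\top\bar\Sigma c)^{1/2},\qquad \operatorname{Cov}G_j\succeq\bar\Sigma+(n-1)\operatorname{Cov}\varphi_j.$$

The first inequality gives (a) with $\Sigma_j=(\kappa/\mu)^2\bar\Sigma$. It also gives $\operatorname{Cov}\varphi_j\preceq\kappa^2\bar\Sigma/2$. Therefore
$$n\operatorname{Cov}\varphi_j+\Sigma_j\preceq(n-1)\operatorname{Cov}\varphi_j+\Big(\frac{\kappa^2}2+\frac{\kappa^2}{\mu^2}\Big)\bar\Sigma\preceq(1+C_0\mu)\operatorname{Cov}G_j.$$
Summing over $j$ and using (3) proves (c). Finally, (b) follows from (3) with $w=\sum_is(Z_i)$. ∎

## 3. The functional $V$

Put $v(K)=K^2/H(K)$. The function $H$ is nondecreasing and $H(K)/K$ is nonincreasing. Hence, for $b,K\ge1$,
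$$b\,v(K)\le v(bK)\le b^2v(K),\qquad v(D)=D^{-2\alpha},\qquad \Lambda^{\frac1{2\alpha+2}}\le D\le\Lambda^{\frac1{2\alpha+1}}.\tag{4}$$
Given a design, write $\gamma_{jk}=E[\xi\psi_{jk}(\xi)]$ and $\gamma_{j\cdot}=(\gamma_{jk})_k$.

**Lemma 5.** The function $\sqrt V$ is a norm, and it is nondecreasing in each $|\gamma_k|$. Moreover $V_1\le V\le V_{\pi/2}$, where
$$V_b(\gamma)=\inf_{\sum_j\gamma_{j\cdot}=\gamma}\ \sum_j\Big(\frac{b\,|\gamma_{j\cdot}|_2^2}{n_j}+\frac{2\pi|\gamma_{j\cdot}|_1^2}{n_j^2\mu_j^2}\Big).$$
For an index set $A$ of size $K$, we have $v(K)\le V(1_A)\le8v(K)$.

*Proof.* The map $(\psi,s)\mapsto\psi^2/s$ is convex, so $V$ is convex. Replacing $(\psi_{jk},s_{jk})$ by $(c_k\psi_{jk},c_k^2s_{jk})$ shows that $V$ is monotone and homogeneous of degree two. Thus $\sqrt V$ is a seminorm.

Every design satisfies $\gamma_{jk}^2\le E\psi_{jk}^2$. By (1) and Cauchy–Schwarz it also satisfies
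$$|\gamma_{j\cdot}|_1\le E\Big[|\xi|\sum_k|\psi_{jk}(\xi)|\Big]\le\sqrt{2/\pi}\,\Big(\sum_ks_{jk}\Big)^{1/2}.$$
So $V\ge V_1$, and $\sqrt V$ is a norm. The bound $V\le V_{\pi/2}$ follows from the design
$$\psi_{jk}=\sqrt{\pi/2}\,\gamma_{jk}\operatorname{sign},\qquad s_{jk}=\tfrac\pi2|\gamma_{jk}|\,|\gamma_{j\cdot}|_1.$$

For $\gamma=1_A$, the choice $\gamma_{j\cdot}=(h_j(K)/H(K))1_A$ gives $V\le\frac{5\pi}2v(K)$. Conversely, for any decomposition put $x_j=\sum_{k\in A}|\gamma_{jk}|$, so that $\sum_jx_j\ge K$. The objective defining $V_1$ is then at least $\sum_jx_j^2/h_j(K)\ge K^2/H(K)$. ∎

Let $\beta\ge1/2$ and $W\ge4$. The filter $\gamma^{\beta,W}$ is at least $1/2$ when $\omega_k\le W/4$, and it vanishes when $\omega_k\ge W$. Lemma 5 and (4) therefore give
$$V(\gamma^{\beta,W})\asymp v(W),\qquad r\asymp D^{-2\alpha}.\tag{5}$$
They also show that near-minimisers in the definition of $r$ satisfy $W\asymp D$.

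**Lemma 6 (regular designs).** Let $\gamma_k=\gamma_{-k}\ge0$ and $B\ge4$. There is a design for $\gamma$ of cost at most $(1+C/B)V(\gamma)$ that is symmetric under $k\mapsto-k$ and satisfies
$$\gamma_{jk}\ge0,\qquad \|\psi_{jk}\|_\infty\le2B^5\gamma_{jk}.$$

*Proof.* Take a design of cost at most $(1+1/B)V(\gamma)$ and average it with its mirror image. Then make three changes, each of which preserves symmetry.

1. Set $\psi_{jk}=0$ whenever $\gamma_{jk}\le0$. For each $k$, multiply the remaining $\psi_{jk}$ by a common factor in $[0,1]$ to restore $\sum_j\gamma_{jk}=\gamma_k$.

2. Whenever $E\psi_{jk}^2>B^2\gamma_{jk}^2$, replace $\psi_{jk}$ by $\sqrt{\pi/2}\,\gamma_{jk}\operatorname{sign}$. This lowers the cost. Before the change we had $\sum_kE\psi_{jk}^2/s_{jk}\le1$, so the supremum in (1) grows by at most $\pi/(2B^2)$. Now $E\psi_{jk}^2\le B^2\gamma_{jk}^2$ for all $j,k$.

3. Clip $\psi_{jk}$ at $\pm B^5\gamma_{jk}$. Clipping occurs with probability at most $B^{-8}$. By Hölder's inequality, $E[\xi\psi_{jk}]$ changes by at most $3^{1/4}\cdot B\gamma_{jk}\cdot B^{-2}\le2\gamma_{jk}/B$. Restore it by rescaling $\psi_{jk}$ by a factor at most $(1-2/B)^{-1}$.

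Finally, multiply all $s_{jk}$ by $1+C/B$ to restore (1). ∎

## 4. The lower bound in Theorem 2

**Lemma 7 (private Cramér–Rao inequality).** Let $(G_k)_{k\in J}$ be finitely many square-integrable functions of a CDP transcript in the regression model. Put $\gamma_k=E_f[G_k\sum_{j,i}\xi_{ji}e_k(X_{ji})]$. Then
$$\sum_{k\in J}\operatorname{Var}_fG_k\ge\frac{V(\gamma)}{1+C_0\mu_*}.$$

*Proof.* Apply Theorem 1 and define
$$\psi_{jk}(y)=\frac{n_j}2\int_0^1\big[\varphi_{jk}(x,f(x)+y)-\varphi_{jk}(x,f(x)-y)\big]e_k(x)\,dx,\qquad s_{jk}=\frac{n_j^2\mu_j^2}4(\Sigma_j)_{kk}.$$
These functions are odd. By (b) and the symmetry of $\xi$, we have $\sum_jE[\xi\psi_{jk}(\xi)]=\gamma_k$.

For $c\in\mathbb R^J$, apply (a) with the vector $c(x)=(c_ke_k(x))_k$. Jensen's inequality and orthonormality give
$$\Big|\sum_kc_k\psi_{jk}(y)\Big|\le\frac{n_j\mu_j}2\Big(\int_0^1c(x)^\top\Sigma_jc(x)\,dx\Big)^{1/2}=\Big(\sum_kc_k^2s_{jk}\Big)^{1/2}.$$
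Since $c$ is arbitrary, (1) holds.

Also $E\psi_{jk}^2\le n_j^2E\varphi_{jk}^2$. So the cost of this design is at most $\sum_j\operatorname{tr}(n_j\operatorname{Cov}\varphi_j+\Sigma_j)$, and (c) finishes the proof. ∎

We now follow the van Trees route to Pinsker's bound [14, 15], with Lemma 7 in place of the classical information inequality.

**Least favourable variances.** Let $J=\{|k|\le K_0\}$, where $K_0$ is so large that $V(\gamma^{\alpha,2\pi K_0})\ge r$. For $t\in[0,\infty)^J$ with $\sum_k\omega_k^{2\alpha}t_k\le R^2$, put
$$F(t)=\inf_{\gamma\in\mathbb R^J}\Big\{\sum_kt_k(1-\gamma_k)^2+V(\gamma)\Big\}.$$
The expression in braces is linear in $t$ and convex in $\gamma$, and $t$ ranges over a compact convex set. The minimax theorem gives
$$\max_tF(t)=\inf_\gamma\Big\{R^2\max_{k\in J}(1-\gamma_k)^2\omega_k^{-2\alpha}+V(\gamma)\Big\}.$$

Given $\gamma$, write the inner maximum as $W^{-2\alpha}$ with $W\in(0,\infty]$. Then $|\gamma_k|\ge\gamma_k^{\alpha,W}$ on $J$. If $W\le2\pi K_0$, the expression in braces is at least $r$ by monotonicity of $V$. Otherwise $V(\gamma)\ge r$ by the choice of $K_0$. So some $t$ satisfies $F(t)\ge r$.

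**Removing large coordinates.** Put $\tau=(r\Lambda)^{-1/4}$. By (4) and (5), $\tau\lesssim\Lambda^{-c}$ for some $c>0$. The set $A=\{k:\omega_k^{2\alpha}t_k>\tau R^2\}$ has at most $1/\tau$ elements. Let $t'=t1_{A^c}$.

Resetting any $\gamma$ to equal $1$ on $A$ increases $\sqrt{V(\gamma)}$ by at most
$$\sqrt{V(1_A)}\lesssim\tau^{-1}\Lambda^{-1/2}=\tau\sqrt r.$$
Hence $\sqrt{F(t)}\le\sqrt{F(t')}+C\tau\sqrt r$, and so $F(t')\ge(1-o(1))r$.

**The prior.** Fix a small $\epsilon>0$. Choose a smooth compactly supported density with second moment at most $1-\epsilon$ and Fisher information at most $1+2\epsilon$. A smoothly truncated Gaussian will do. Draw $\zeta_k$ independently from it. Set $\theta_k=\sqrt{t'_k}\,\zeta_k$ on $J$ and $\theta_k=0$ elsewhere, and call this prior $\Pi$.

Since $\sum_k(\omega_k^{2\alpha}t_k')^2\le\tau R^4$, Hoeffding's inequality gives
$$\Pi(f\notin\Theta(\alpha,R))\le e^{-c_\epsilon/\tau}=o(r).$$
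By projection we may assume $\hat f\in\Theta(\alpha,R)$. The loss is then bounded on the support of $\Pi$. So the maximal risk is at least the Bayes risk minus $o(r)$.

**The Bayes risk.** Let $\hat\theta_k=\langle\hat f,e_k\rangle$ and $\gamma_k(\theta)=\partial E_\theta\hat\theta_k/\partial\theta_k$. Differentiation under the integral shows that $\gamma_k(\theta)$ is the quantity in Lemma 7. Put $\bar\gamma=\int\gamma(\theta)\,d\Pi$.

Integration by parts in $\theta_k$, followed by Cauchy–Schwarz, gives
$$\int(E_\theta\hat\theta_k-\theta_k)^2\,d\Pi\ge\frac{t'_k(1-\bar\gamma_k)^2}{1+2\epsilon}.$$
This is trivial when $t_k'=0$. Lemma 7 and the convexity of $V$ give
$$\int\sum_{k\in J}\operatorname{Var}_\theta\hat\theta_k\,d\Pi\ge\frac{V(\bar\gamma)}{1+C_0\mu_*}.$$
Adding squared bias and variance, the Bayes risk is at least $F(t')/\big((1+2\epsilon)(1+C_0\mu_*)\big)$. Let $\Lambda\to\infty$ and then $\epsilon\to0$. ∎

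## 5. The first round: choosing the filter

The first round uses a vanishing fraction of the records and spreads the budget over all resolutions. Its coefficient estimates are therefore too noisy by a power of $\log\Lambda$. However, comparing the risks of two filters only requires estimating a quadratic functional. At bandwidth $D$ this gains a factor $D^{-1/2}$, which absorbs every logarithmic loss.

This section treats both bases. For the trigonometric basis, take $I_0=\{0\}$ and $I_l=\{2^{l-1}\le|k|<2^l\}$. With these levels, $\Theta(\alpha,R)\subset\mathcal F(\alpha,R)$.

Both bases satisfy $\sup_x\sum_{k\in I_l}e_k(x)^2\lesssim2^l$. Wavelets also satisfy $\sup_x\sum_{k\in I_l}|e_k(x)|\lesssim2^{l/2}$. Let $\mathsf P_l$ be the projection onto levels at most $l$. For $f\in\mathcal F(\alpha,R)$,
$$\|f\|_\infty\lesssim1,\qquad\|f-\mathsf P_lf\|_\infty\lesssim2^{l(1/2-\alpha)}.\tag{6}$$

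Put $\lambda=\log\Lambda$ and $\eta=1/\lambda$. Write $x\lessapprox y$ for $x\le C\lambda^Cy$. An event is *overwhelming* if it fails with probability $O(\Lambda^{-b})$ for every fixed $b$. All such bounds below are uniform, so we may intersect polynomially many of these events.

### Labels and weights

The seed independently gives each record a public label $1$, $2$ or $3$, with probabilities $\eta$, $\eta$ and $1-2\eta$. Let $n_j^a$ be the number of records of server $j$ with label $a$. A server makes one release for each label, and omits it if $n_j^a=0$.

Each record enters only one release. By adaptive composition, it suffices to check that each release is private given the earlier transcript.

Let $l_*$ be the largest integer with $2^{l_*}\le\Lambda^{1/2}$. For $l\le l_*$ put
$$w_{jl}=\frac{h_j(2^l)}{H(2^l)},\qquad \sigma_l^2=\frac{2^l}{H(2^l)},\qquad b_l^a=\sum_j\frac{w_{jl}n_j^a}{n_j}.$$
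The sequence $\sigma_l^2$ is nondecreasing and lies in $[\Lambda^{-1},\Lambda^{-1/2}]$. The definition of $h_j$ gives
$$\sum_j\frac{w_{jl}^2}{n_j}\le\sigma_l^2,\qquad\sum_j\frac{2^lw_{jl}^2}{n_j^2\mu_j^2}\le\sigma_l^2.\tag{7}$$

By (7) and Hoeffding's inequality, the event that every $b_l^a$ is at least half its mean is overwhelming. If it fails, the protocol outputs $0$.

### Releases

For $a=1,2$, $l\le l_*$ and $k\in I_l$, server $j$ releases
$$S^a_{jk}=\sum_{i:\text{ label }a}[Y_{ji}]_\lambda\,e_k(X_{ji})+\frac{C\lambda^22^{l/2}}{\mu_j}\,\zeta^a_{jk}.$$
Here $[\cdot]_\lambda$ denotes clipping to $[-\lambda,\lambda]$. For density estimation, replace $[Y_{ji}]_\lambda$ by $1$. The $\zeta^a_{jk}$ are independent. They are standard Gaussian for the trigonometric basis and standard Laplace for wavelets.

Each level has sensitivity $O(\lambda2^{l/2})$, in $\ell_2$ in the first case and in $\ell_1$ in the second. There are at most $\lambda$ levels. For a suitable $C$, the release is therefore GDP or pure DP, respectively.

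Define
$$\tilde\theta^a_k=\frac1{b_l^a}\sum_j\frac{w_{jl}}{n_j}S^a_{jk},\qquad\Delta^a_k=\tilde\theta^a_k-\theta_k\qquad(k\in I_l).$$

**Lemma 8.** Condition on labels for which the protocol does not abort. Then $\Delta^1$ and $\Delta^2$ are independent. For every fixed vector $c$ supported on levels at most $l\le l_*$, the bound $|\langle c,\Delta^a\rangle|\lessapprox\sigma_l|c|_2$ holds on an overwhelming event.

*Proof.* The two vectors use disjoint records and independent noise. Since there are at most $\lambda$ levels and $\sigma_l$ is nondecreasing, it suffices to treat $c$ supported on $I_l$.

The only bias comes from clipping. By (6), it is at most $Ce^{-\lambda^2/4}|c|_2\le\sigma_l|c|_2$.

The centred part is a sum of independent record terms and noise terms. Since $\mu_j\le1$, the second inequality in (7) gives $2^{l/2}w_{jl}/n_j\le\sigma_l$. So each record term is bounded by $C\lambda^2\sigma_l|c|_2$. Because $X$ has a bounded density, the first inequality in (7) bounds their total variance by $C\lambda^4\sigma_l^2|c|_2^2$. By the second inequality, the squared coefficients of the noise variables sum to at most $C\lambda^6\sigma_l^2|c|_2^2$.

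Bernstein's inequality now bounds the centred part by $C\lambda^5\sigma_l|c|_2$, except with probability $Ce^{-\lambda^2}$. ∎

### Selection

We use a finite family $\Gamma$ of filters, each with a penalty.

- *Trigonometric basis.* Take all $\gamma^{\beta,W}$ with integer $W\in[4,\Lambda^{1/2}]$ and $\beta\in[\frac12,\lambda]\cap(\frac12+\Lambda^{-1}\mathbb Z)$. Put $\operatorname{pen}(\gamma)=V(\gamma)$.
- *Wavelets.* For each $l\le l_*$, take the indicator of the levels at most $l$, with penalty $v(2^l)$.

Let $l(\gamma)\le l_*$ be the top level in the support of $\gamma$. In both cases $\operatorname{pen}(\gamma)\asymp v(2^{l(\gamma)})$. Define
$$Q(\gamma)=\sum_k(1-\gamma_k)^2\theta_k^2+\operatorname{pen}(\gamma),\qquad \hat Q(\gamma)=\sum_k(\gamma_k^2-2\gamma_k)\tilde\theta^1_k\tilde\theta^2_k+\operatorname{pen}(\gamma).$$
Let $\hat\gamma$ minimise $\hat Q$ over $\Gamma$, and put $\hat l=l(\hat\gamma)$. Define the pilot estimator and its error by
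$$\tilde f=\sum_{l\le\hat l}\sum_{k\in I_l}\tilde\theta_k^1e_k,\qquad u=f-\tilde f.$$

**Lemma 9.** Let $\gamma^\circ\in\Gamma$ be deterministic, with $2^{l(\gamma^\circ)}\asymp D$ and $Q(\gamma^\circ)\lesssim D^{-2\alpha}$. On an overwhelming event,
$$Q(\hat\gamma)\le(1+o(1))Q(\gamma^\circ),\qquad2^{\hat l}\lesssim D,\qquad\|u\|_2\lessapprox D^{-\alpha},\qquad\|u\|_\infty\lessapprox D^{1/2-\alpha}.$$

*Proof.* Fix $\gamma\in\Gamma$, and put
$$l=l(\gamma)\vee l(\gamma^\circ),\qquad q=Q(\gamma)+Q(\gamma^\circ),\qquad d_k=(1-\gamma_k)^2-(1-\gamma_k^\circ)^2.$$
The difference between $\hat Q(\gamma)-\hat Q(\gamma^\circ)$ and $Q(\gamma)-Q(\gamma^\circ)$ is
$$\mathcal E=\sum_kd_k\theta_k(\Delta_k^1+\Delta_k^2)+\sum_kd_k\Delta^1_k\Delta_k^2.$$

The vector $d$ is supported on levels at most $l$. Since $|d_k|\le(1-\gamma_k)+(1-\gamma_k^\circ)$, we have $\sum_kd_k^2\theta_k^2\le2q$. Since $|d_k|\le1$, Lemma 8 applied to coordinate vectors gives $\sum_k(d_k\Delta^1_k)^2\lessapprox2^l\sigma_l^2$.

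Now apply Lemma 8 to both sums in $\mathcal E$, conditioning on $\Delta^1$ in the second. Using $2^l\sigma_l^2=v(2^l)\lesssim q$, we get
$$|\mathcal E|\lessapprox\sigma_l\sqrt q+2^{l/2}\sigma_l^2\lesssim2^{-l/2}q\lesssim D^{-1/2}q.$$
By (4) and a union bound, $|\mathcal E|\le o(1)\,q$ for all $\gamma\in\Gamma$ at once. Taking $\gamma=\hat\gamma$ proves the first claim.

Next, $v(2^{\hat l})\lesssim Q(\hat\gamma)\lesssim v(D)$, so $2^{\hat l}\lesssim D$ by (4). Also
$$\|u\|_2^2\lessapprox Q(\hat\gamma)+2^{\hat l}\sigma_{\hat l}^2\lesssim D^{-2\alpha}.$$
Finally, choose $l\ge\hat l$ with $2^l\asymp D$. Then $\|u\|_\infty\le C2^{l/2}\|u\|_2+\|f-\mathsf P_lf\|_\infty$, and (6) gives the last claim. ∎

## 6. The second round

Each final estimator below is projected onto the $L_2$ ball of radius $\lambda$. For large $\Lambda$ this does not increase the loss. It also ensures that the complement of an overwhelming event contributes $o(D^{-2\alpha})$ to the risk.

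It therefore suffices to bound the risk conditionally on the labels and the first round, on an overwhelming event. Under this conditioning, the records with label 3 are still independent and have their original law.

### 6.1 The upper bound in Theorem 2

**The comparison filter.** Choose $W_0\asymp D$ attaining $r$ up to a factor $1+o(1)$. Let $W=\lceil W_0\rceil$, and let $\beta$ be the largest grid point not exceeding $\alpha$. Since $\alpha>1/2$, (4) shows that $\gamma^\circ=\gamma^{\beta,W}$ belongs to $\Gamma$ for large $\Lambda$.

On $\Theta(\alpha,R)$, its squared bias is at most $R^2W^{-2\beta}=(1+o(1))R^2W_0^{-2\alpha}$. The difference $\gamma^\circ-\gamma^{\alpha,W_0}$ is uniformly $o(1)$ and has $O(D)$ nonzero coordinates. By Lemma 5, the values of $V$ at the two filters differ by $o(r)$. Lemma 9 therefore gives
$$Q(\hat\gamma)\le(1+o(1))\,r.\tag{8}$$

**The protocol.** For each $\gamma\in\Gamma$, fix in advance a design from Lemma 6 with $B=\lambda$. Using the design of $\hat\gamma$, server $j$ releases, for each $k$ in the support of $\hat\gamma$,
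$$U_{jk}=\frac1{n_j}\sum_{i:\text{ label }3}\psi_{jk}\big(Y_{ji}-\tilde f(X_{ji})\big)e_k(X_{ji})+N\Big(0,\frac{4s_{jk}}{n_j^2\mu_j^2}\Big),$$
with independent noises.

The design is symmetric and $e_k^2+e_{-k}^2=2$. So (1) gives $\sum_k\psi_{jk}(y)^2e_k(x)^2/s_{jk}\le1$ for all $x,y$. Changing one record therefore shifts the standardised Gaussian vector by at most $\mu_j$ in Euclidean norm, and the release is GDP.

The estimator has coefficients
$$\hat\theta_k=\hat\gamma_k\tilde\theta^1_k+\frac1{1-2\eta}\sum_jU_{jk}$$
on the support of $\hat\gamma$, and zero elsewhere.

**Bias.** Let $g_{jk}(t)=E\psi_{jk}(\xi+t)$. Then $g_{jk}(0)=0$ and $g_{jk}'(0)=\gamma_{jk}$. Differentiating the Gaussian density twice gives $\|g_{jk}''\|_\infty\lesssim\|\psi_{jk}\|_\infty\lessapprox\gamma_{jk}$.

Put $\rho_j=n_j^3/((1-2\eta)n_j)\le2$, where $n_j^3$ is the number of records with label 3. Put $u_k=\langle u,e_k\rangle$. The conditional mean of $\hat\theta_k$ is
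$$\hat\gamma_k\theta_k+\Big(\sum_j\rho_j\gamma_{jk}-\hat\gamma_k\Big)u_k+\sum_j\rho_j\big\langle g_{jk}(u)-\gamma_{jk}u,\ e_k\big\rangle.\tag{9}$$

For the second term, apply Hoeffding's inequality to the labels. On an overwhelming event, for all $\gamma\in\Gamma$ and all $k$,
$$\Big(\sum_j\rho_j\gamma_{jk}-\gamma_k\Big)^2\lessapprox\sum_j\frac{\gamma_{jk}^2}{n_j}\lesssim V(\gamma).$$
So the squares of the second terms in (9) sum to $\lessapprox V(\hat\gamma)\|u\|_2^2\lessapprox D^{-4\alpha}$.

The third term is $\lessapprox\|u\|_2^2$ in absolute value, because $\sum_j\gamma_{jk}\le1$ and $|e_k|\le\sqrt2$. There are $O(D)$ indices $k$, so the squares of the third terms sum to $\lessapprox D^{1-4\alpha}$.

Since $\alpha>1/2$ and $D$ grows at least as a power of $\Lambda$, both sums are $o(r)$. The squared bias is thus at most $\sum_k(1-\hat\gamma_k)^2\theta_k^2+o(r)$.

**Variance.** The total variation distance between $N(t,1)$ and $N(0,1)$ is at most $|t|$. Hence
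$$E\psi_{jk}(\xi+t)^2\le E\psi_{jk}(\xi)^2+|t|\,\|\psi_{jk}\|_\infty^2.$$
Here $\|\psi_{jk}\|_\infty^2\lessapprox\gamma_{jk}^2\le E\psi_{jk}(\xi)^2$, and $\|u\|_\infty\lessapprox D^{1/2-\alpha}$. It follows that
$$E\big[\psi_{jk}(\xi+u(X))^2e_k(X)^2\big]\le(1+o(1))E\psi_{jk}(\xi)^2.$$
The total variance is therefore at most $1+o(1)$ times the cost of the design, and so at most $(1+o(1))V(\hat\gamma)$.

The conditional risk is at most $Q(\hat\gamma)+o(r)$, and (8) completes the proof of Theorem 2. ∎

### 6.2 Proof of Theorem 4

Apply Lemma 9 with $\gamma^\circ$ the indicator of the levels at most $l$, where $2^l\asymp D$. This gives $Q(\hat\gamma)\lesssim D^{-2\alpha}$. Put $K=2^{\hat l}$. For each $k$ in a level at most $\hat l$, server $j$ releases
$$U_{jk}=\frac1{n_j}\sum_{i:\text{ label }3}\sqrt{\pi/2}\,\operatorname{sign}\big(Y_{ji}-\tilde f(X_{ji})\big)e_k(X_{ji})+\frac{C\sqrt K}{n_j\mu_j}\zeta_{jk},$$
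with independent standard Laplace variables $\zeta_{jk}$. The $\ell_1$ sensitivity is $O(\sqrt K/n_j)$, so the release is pure DP. The estimator has coefficients
$$\hat\theta_k=\tilde\theta_k^1+\frac1{b^3_{\hat l}}\sum_jw_{j\hat l}\,U_{jk}.$$

Its conditional mean is $\tilde f+\mathsf P_{\hat l}\,g(u)$, where $g(t)=\sqrt{\pi/2}\,E\operatorname{sign}(\xi+t)$. This function satisfies $|g(t)-t|\lesssim t^2$. So the squared bias is at most
$$\|f-\mathsf P_{\hat l}f\|_2^2+C\|u\|_\infty^2\|u\|_2^2\lesssim D^{-2\alpha}.$$
By (7), the total variance is $O(K\sigma_{\hat l}^2)=O(v(K))=O(D^{-2\alpha})$.

For density estimation, replace $\sqrt{\pi/2}\operatorname{sign}(\cdot)$ by $1$ and omit $\tilde\theta_k^1$ from $\hat\theta_k$. The conditional mean is then exactly $\mathsf P_{\hat l}f$. The variance bound is unchanged, because $f$ is bounded.

If $m=1$, the server runs both rounds itself and sends a single message. If $n_j\equiv1$, each server has one label and makes one release. ∎

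## 7. Proof of Corollary 3

**(i)** For large $\Lambda$ we have $D=M^{1/(2\alpha+2)}$. Lemma 5 and Cauchy–Schwarz give the lower bound below, and the choice $\gamma_{j\cdot}=(n_j^2\mu_j^2/M)\gamma$ gives the upper bound:
$$\frac{2\pi|\gamma|_1^2}M\le V(\gamma)\le\frac{2\pi|\gamma|_1^2}M+\frac{\pi|\gamma|_2^2}{2M}\max_jn_j\mu_j^2.$$
For $\gamma=\gamma^{\alpha,W}$ with $W\asymp D$, the last term is negligible and $|\gamma|_1\sim\alpha W/(\pi(\alpha+1))$. Hence
$$r\sim\min_W\Big\{R^2W^{-2\alpha}+\frac{2\alpha^2W^2}{\pi(\alpha+1)^2M}\Big\}.$$
Minimising over $W$ gives the stated value.

In this regime the optimal design is explicit. Each server uses only the signs of its residuals, and adds noise whose variance at frequency $k$ is proportional to $\gamma_k$.

**(ii)** Now $D=N^{1/(2\alpha+1)}$ for large $\Lambda$. Lemma 5 gives $V(\gamma)\ge|\gamma|_2^2/N$. For the reverse bound, fix $b>0$, put $\chi(y)=[y]_b/E(\xi[\xi]_b)$, and take
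$$\psi_{jk}=\frac{n_j}N\gamma_k\chi,\qquad s_{jk}=\frac{n_j^2}{N^2}\|\chi\|_\infty^2|\gamma_k|\,|\gamma|_1.$$
For Pinsker filters with $W\asymp D$, the cost is $(E\chi(\xi)^2+o(1))|\gamma|_2^2/N$. As $b\to\infty$ we have $E\chi(\xi)^2\to1$. Hence
$$r\sim\min_W\big\{R^2W^{-2\alpha}+|\gamma^{\alpha,W}|_2^2/N\big\},$$
which is Pinsker's value.

For the lower bound on $\mathcal R$, repeat Section 4 with $V(\gamma)$ replaced by $|\gamma|_2^2/N$. The ordinary Cramér–Rao inequality then replaces Lemma 7, and the factor $1+C_0\mu_*$ does not appear.

**(iii)** Every subsequence has a further subsequence along which $\mu_1\to0$ or $\mu_1$ is bounded below. Theorem 2 applies in the first case and part (ii) in the second. ∎

## 8. What one round can do

**Known smoothness.** One round already removes the logarithmic gap in the global rate of [1], and does so with $\delta_j=0$. Run the release of Section 6.2 on all records, with $\tilde f=0$ and $K\asymp D$. This estimates $g\circ f$.

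Composition with a smooth function vanishing at $0$ maps bounded subsets of $B^\alpha_{2,\infty}\cap L_\infty$ to bounded subsets [17, Chapter 5]. So, for $\alpha$ below the regularity of the basis, $g\circ f$ is estimated with risk $O(D^{-2\alpha})$. Clip the estimate to $g([-C,C])$, where $C$ is the bound on $\|f\|_\infty$ from (6), and apply $g^{-1}$. This map is Lipschitz on that interval, so $f$ is also estimated with risk $O(D^{-2\alpha})$.

**Unknown smoothness.** In the local model, one round does not suffice. The following is the regression form of the phenomenon identified in [3]. We include a proof because the statement in [3] is too broad.

**Proposition 10.** Let $n_j\equiv1$ and $1/2<\alpha_1<\alpha_2$. For large $\Lambda$, every one-round pure DP protocol satisfies
$$\sup_{\alpha\in[\alpha_1,\alpha_2]}\ \sup_{f\in\mathcal F(\alpha,R)}\Big(\frac\Lambda{\log\Lambda}\Big)^{\frac\alpha{\alpha+1}}E\|\hat f-f\|_2^2\ge c>0.$$

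*Proof.* Here $\Lambda=\sum_j\mu_j^2$. Condition on the seed. Let $\nu_j$ be the law of message $j$ at a fixed reference record. The densities $q_j(t\mid x,y)$ of that message with respect to $\nu_j$ may be taken to satisfy $|q_j-1|\le2\mu_j$ and $q_j\ge1/e$.

Let $\phi$ be the standard normal density. The derivative in $\theta_k$ of the marginal density of message $j$ at $t$ is $\langle\chi^f_{jt},e_k\rangle$, where
$$\chi^f_{jt}(x)=-\int\big(q_j(t\mid x,y)-1\big)\phi'(y-f(x))\,dy.$$
We have $|\chi^0_{jt}|\lesssim\mu_j$ and $|\chi^f_{jt}-\chi^0_{jt}|\lesssim\mu_j|f|$.

The trace of the Fisher information of $T$ for $(\theta_k)_{k\in I_l}$ is therefore $O(a_l+\Lambda\|f\|_2^2)$, where
$$a_l=E_{\rm seed}\sum_j\int\sum_{k\in I_l}\langle\chi^0_{jt},e_k\rangle^2\,d\nu_j(t).$$
Bessel's inequality gives $\sum_la_l\lesssim\Lambda$.

At least $c\log\Lambda$ levels $l$ satisfy $2^{l(2\alpha+2)}=\Lambda/\log\Lambda$ for some $\alpha\in[\alpha_1,\alpha_2]$. One of them has $a_l\lesssim\Lambda/\log\Lambda$. On that level, put a smooth product prior on the cube $|\theta_k|\le c2^{-l(\alpha+1/2)}$, which lies in $\mathcal F(\alpha,R)$. On this cube $\|f\|_2^2=o(1/\log\Lambda)$.

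The van Trees inequality [14] bounds the Bayes risk below by the squared dimension, divided by the sum of the traces of the averaged data information and the prior information. This is at least
$$\frac{c\,2^{2l}}{\Lambda/\log\Lambda+2^{l(2\alpha+2)}}\asymp\Big(\frac{\log\Lambda}\Lambda\Big)^{\frac\alpha{\alpha+1}}.\qquad∎$$

## 9. Scope

The exact constant is established for GDP and CDP. Outside the cases in Corollary 3(ii) and (iii), it requires $\mu_*\to0$. For fixed budgets, Theorem 2 determines the risk within the factor $1+C_0\mu_*$. For pure DP, the lower bound of Theorem 2 applies and Theorem 4 gives the exact rate, but the exact constant remains open. Pointwise risk is not treated here, and nothing above bears on the pointwise results of [1, 3].

## References

1. T. T. Cai, A. Chakraborty, L. Vuursteen. Optimal federated learning for nonparametric regression with heterogeneous distributed differential privacy constraints. arXiv:2406.06755.
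2. T. T. Cai, Y. Li. A van Trees lower bound for fully interactive differentially private federated learning. arXiv:2605.19813.
3. T. T. Cai, A. Chakraborty, L. Vuursteen. The cost of adaptation under differential privacy: optimal adaptive federated density estimation. arXiv:2512.14337.
4. C. Butucea, A. Dubois, M. Kroll, A. Saumard. Local differential privacy: elbow effect in optimal density estimation and adaptation over Besov ellipsoids. *Bernoulli* 26 (2020).
5. C. Lalanne, S. Gadat. Privately learning smooth distributions on the hypercube by projections. *ICML* (2024).
6. M. S. Pinsker. Optimal filtering of square-integrable signals in Gaussian noise. *Problems Inform. Transmission* 16 (1980).
7. S. Efromovich, M. S. Pinsker. A learning algorithm for nonparametric filtering. *Automat. Remote Control* 45 (1984).
8. L. Steinberger. Efficiency in local differential privacy. *Ann. Statist.* 52 (2024).
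9. N. Kalinin, L. Steinberger. Efficient estimation of a Gaussian mean with local differential privacy. *AISTATS* (2025).
10. A. Nikolov, H. Tang. General Gaussian noise mechanisms and their optimality for unbiased mean estimation. arXiv:2301.13850.
11. J. Dong, W. J. Su, L. Zhang. A central limit theorem for differentially private query answering. arXiv:2103.08721.
12. M. Bun, T. Steinke. Concentrated differential privacy: simplifications, extensions, and lower bounds. *TCC* (2016).
13. J. Dong, A. Roth, W. J. Su. Gaussian differential privacy. *J. R. Stat. Soc. B* 84 (2022).
14. R. D. Gill, B. Y. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1 (1995).
15. E. Belitser, B. Y. Levit. On minimax filtering over ellipsoids. *Math. Methods Statist.* 4 (1995).
16. A. Cohen, I. Daubechies, P. Vial. Wavelets on the interval and fast wavelet transforms. *Appl. Comput. Harmon. Anal.* 1 (1993).
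17. T. Runst, W. Sickel. *Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations.* De Gruyter (1996).
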